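# Anonymous Tie-Breaking in First-Price Auctions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the complexity of computing a Bayes–Nash equilibrium of a single-item first-price auction with a finite set of bids. This problem is known to be PPAD-hard when bidders hold inconsistent beliefs, and when the tie-breaking rule may favor some bidders over others. These results leave open the standard model, in which values are independent, priors are common, and ties are broken uniformly.

We prove that the standard model is PPAD-complete. For every constant $\gamma>0$, this holds at error $N^{-\gamma}$, where $N$ is the number of bidders, even if each bidder's value is either zero or one other number. Hence the known polynomial-time approximation scheme cannot be made fully polynomial unless PPAD $=$ FP.

As in contract design, an anonymous rule can treat agents differently, because each agent faces the crowd with herself removed. We use this effect to let a bidder carry a private variable that is invisible in the aggregate bid distribution. The same construction shows that all-pay auctions are PPAD-hard.

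## 1 Introduction

The first-price auction is one of the basic formats of auction theory. Each bidder draws a private value and submits a bid, and the highest bidder wins and pays her bid. In this work, values are drawn *independently* from commonly known distributions, bids come from a finite set, and ties are broken *uniformly at random*. Equilibria exist in this model [Ath01], and we ask whether they can be computed efficiently.

Filos-Ratsikas, Giannakopoulos, Hollender, Lazos and Poças [FGH+23] proved PPAD-completeness when bidders may disagree about each other's distributions, and posed the case of common priors as an open problem. Chen and Peng [CP23] proved hardness for common priors, but with a tie-breaking rule that depends on the identities of the tied bidders. For uniform tie-breaking they gave a polynomial-time approximation scheme (PTAS). Both reductions rely on a feature that lets one bidder single out another, and the standard model appears to have no such feature.

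Brüstle, Dütting, Leonardi, Ponitka and Russo [BDL+26] found that this appearance is misleading in contract design. Their *anonymous contracts* pay $w_j$ to each successful agent when $j$ agents succeed. Each agent evaluates these payments against the number of successes among the *others*. If success probabilities are distinct and payments may be negative, this lets an anonymous contract reproduce the expected payments of a discriminatory one.

Uniform tie-breaking is the anonymous contract $w_j=1/j$, and it discriminates in the same way. For example, suppose that three bidders submit the bid $b$ with probabilities $0.2$, $0.5$ and $0.8$, and bid lower otherwise. Then $b$ wins with probability about $0.48$ for the first bidder and about $0.68$ for the third. We show that this effect suffices to encode all of PPAD.

### 1.1 Our Contributions and Techniques

**Results for First-Price Auctions.** Our main result settles the question of [FGH+23] at inverse-polynomial error.

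> **Theorem (Hardness under Uniform Tie-Breaking, Theorem 4.1).** For every constant $\gamma>0$, computing an $N^{-\gamma}$-equilibrium of an $N$-bidder first-price auction with independent values and uniform tie-breaking is PPAD-complete.

The theorem covers mixed strategies with two-point value distributions, and pure strategies with piecewise-constant densities. To our knowledge, it is the first hardness result for this model. Polynomially small error is essentially the limit, since constant error is tractable [CP23]. Our instances have many bidders and unevenly spaced bids, and we do not address the case in which either feature is excluded.

Unlike the principal of [BDL+26], we cannot choose the payments $w_j$, so we choose the probabilities instead. A *carrier* is a bidder who is indifferent among many consecutive bids. She can shift probability between her odd and even bids, while a crowd of small bidders shifts the opposite way. The aggregate does not change, so the other carriers see nothing. She herself sees the crowd's shift, because her own is left out. Her variable can thus pass through bids that many other bidders use, and reach two bids that she shares with one designated partner.

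**Structural Insights.** Two weak interactions between carriers remain. The first arises from ties. It is symmetric, as are the cross effects in any anonymous contract [BDL+26, Section 3.1]. The second arises because crowd members also leave themselves out, and it is skew-symmetric. We tune the two to equal strength, and call the resulting system a *ladder game*.

> **Theorem (Ladder Games, Theorem 3.1).** Solving ladder games is PPAD-hard.

The proof makes the two interactions cancel in one direction and add up in the other. This produces one-way gates.

**Results for All-Pay Auctions.** If losers also pay their bids, the symmetric interaction changes sign, and the reduction survives.

> **Theorem (All-Pay Auctions, Theorem 5.1).** The hardness in Theorem 4.1 also holds for all-pay auctions.

### 1.2 Related Work

**Equilibrium Computation in First-Price Auctions.** The closest predecessors are [FGH+23] and [CP23]. From the latter we adopt the idea of making positive bids rare and expanding utilities to low order. For discrete values and subjective priors, [FGHK24] prove that computing mixed equilibria is PPAD-complete, and relate the discrete and continuous models. For correlated priors, [FGHK25] prove that deciding the existence of a pure equilibrium is NP-hard.

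**Anonymous Contracts and Anonymous Games.** The leave-one-out principle also appears in [BDL+26], but we use none of their theorems as a black box. Hardness for anonymous games was proved in [CDO15] and recently extended to two strategies [Liu26]. These reductions design the payoff tables freely and need exponentially small error. Like [CDO15], we build a base game with a continuum of equilibria and let a perturbation select among them.

**Zero-Sum Structure.** To first order, our auction is a rank contest with linear prizes, as in [BL06]. Such a contest is a zero-sum polymatrix game [CCDP16], and Lemma 4.4 begins with the usual exchange argument for zero-sum games. Combining symmetric and skew-symmetric couplings to obtain one-way transmission is a classical idea from circuit theory, based on the gyrator [Tel48].

## 2 Model and Preliminaries

There are $N$ bidders and a finite set of bids in $[0,1]$ that contains $0$. Values lie in $[0,1]$ and are drawn independently from distributions given in the input. As is standard in this literature, nobody bids above her value.

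### 2.1 Strategies and Utilities

A strategy maps each value to a distribution over bids. Let $H_j(b)$ be the probability that bidder $j$ wins with bid $b$, given the strategies of her rivals. With value $v$, her utility is $(v-b)H_j(b)$ in the first-price auction and $vH_j(b)-b$ in the all-pay auction. A strategy profile is an *$\varepsilon$-equilibrium* if no bidder, at any value in her support, can gain more than $\varepsilon$ by deviating.

In the *discrete model*, value distributions have finite support and strategies are mixed. In the *continuous model*, densities are piecewise constant and strategies are pure monotone step functions. For first-price auctions, computing an $\varepsilon$-equilibrium is in PPAD in both models [FGHK24, FGH+23].

We reduce from Pure-Circuit. An instance consists of nodes and gates, where each node is the output of exactly one gate. A solution assigns values in $\{0,1,\bot\}$ to the nodes, subject to the following rules.

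- A NOR gate has two inputs and one output. If both inputs are $0$, the output is $1$. If some input is $1$, the output is $0$.
- A PURIFY gate has one input and two outputs. At least one output is in $\{0,1\}$. If the input is in $\{0,1\}$, both outputs equal it.

Finding a solution is PPAD-complete [DFHM24].

### 2.2 Analyzing Anonymous Tie-Breaking

When positive bids are rare, winning probabilities depend on the rivals almost only through two leave-one-out sums.

**Lemma 2.1.** *Suppose that each bidder $l$ bids a positive amount with probability at most $\pi_l$, and that $\pi=\sum_l\pi_l\le1/2$. Fix a bidder $j$ and a bid $b>0$. Let $\lambda$ and $\lambda^+$ be the expected numbers of her rivals who bid exactly $b$ and above $b$. Then*
$$\ln H_j(b)=-\lambda^+-\frac\lambda2+\frac{\lambda^2}{24}+O\Big(\pi^4+\sum_l\pi_l^2\Big).$$

*Proof.* Let rival $l$ bid $b$ with probability $\lambda_l$ and above $b$ with probability $\lambda_l^+$. Breaking ties by independent uniform priorities gives
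$$H_j(b)=\int_0^1\prod_{l\ne j}(1-\lambda_l^+-t\lambda_l)\,dt.$$
The integrand is $\exp(-\lambda^+-t\lambda+O(\sum_l\pi_l^2))$. Finally, $\ln\frac{1-e^{-\lambda}}{\lambda}=-\frac\lambda2+\frac{\lambda^2}{24}+O(\lambda^4)$. ∎

## 3 Structural Insights: Ladder Games

A *ladder game* has players $1,\dots,n$, each labeled *short* or *long*, and a perfect matching $i\mapsto i'$. Player $i$ has an integer *range* $\rho_i\ge1$ and an integer *bias* $a_i$, both given in unary. Set $K_{ij}=1$ and $K_{ji}=-1$ whenever $i<j$, $i$ is short and $j$ is long. All other entries of $K$ are zero. The *force* on player $i$ is
$$F_i(x)=a_i+x_{i'}+\sum_jK_{ij}x_j. \tag{1}$$
A *solution* is a vector $x\in\prod_i[-\rho_i,\rho_i]$ such that, for all $i$,
$$F_i(x)>1\Rightarrow x_i=\rho_i\qquad\text{and}\qquad F_i(x)<-1\Rightarrow x_i=-\rho_i.$$

This section proves the following theorem.

**Theorem 3.1.** *Finding a solution of a ladder game is PPAD-hard, even if every matched pair consists of a short and a long player.*

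**Construction.** We first turn a Pure-Circuit instance into a digraph whose arcs have *offsets*.

- A NOR gate contributes an arc of offset $0$ from each input to its output.
- A PURIFY gate with input $u$ and outputs $v_1,v_2$ contributes new nodes $\bar v_1,\bar v_2$. We add an arc $u\to\bar v_1$ of offset $-4$, an arc $u\to\bar v_2$ of offset $4$, and arcs $\bar v_1\to v_1$ and $\bar v_2\to v_2$ of offset $0$.

Each node becomes a gadget of consecutive players, in the order below. We use the same symbol for a player and her variable.

| Players | Label | Range | Bias | Partner |
|---|---|---|---|---|
| six *inputs* per incoming arc | short | $1$ | $0$ | an output for that arc |
| $s$ | long | $3$ | $0$ for in-degree 1, $12$ for in-degree 2 | $\nu$ |
| $\nu$ | short | $M$ | $0$ | $s$ |
| $\mu$ | long | $M$ | $0$ | $w$ |
| $w$ | short | $4$ | $0$ | $\mu$ |
| six *outputs* per outgoing arc | long | $3$ | the arc's offset | an input for that arc |
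| $\nu^\circ$ | short | $M$ | $0$ | a long dummy |
| $\mu^\circ$ | long | $M$ | $0$ | a short dummy |

Dummies have range $1$ and bias $0$. Long dummies precede all gadgets and short dummies follow them, so a dummy affects only her partner.

We call the pairs $(\nu,\mu)$ and $(\nu^\circ,\mu^\circ)$ *buffers*. Let $\tau$ be the number of buffers, and let $C$ be one plus twice the total range of the players outside buffers. We set $M=8C\tau+1$.

**Lemma 3.2.** *In every solution, the force on each buffer player lies in $[-1,1]$.*

*Proof.* List the buffers in order as $(\nu_t,\mu_t)$, and put $P_t=\sum_{r\le t}\nu_r$ and $Q_t=\sum_{r\ge t}\mu_r$. The forces on $\nu_t$ and $\mu_t$ are within $C-1$ of $Q_t$ and $-P_t$, respectively.

If $|Q_t|>C$, then $\nu_tQ_t=M|Q_t|$. Otherwise $\nu_tQ_t\ge-MC$. In both cases $\nu_tQ_t\ge M|Q_t|-2MC$. Likewise, $-\mu_tP_t\ge M|P_t|-2MC$. Since $\sum_t\nu_tQ_t=\sum_t\mu_tP_t$, summing these inequalities gives
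$$\sum_t(|P_t|+|Q_t|)\le4C\tau.$$
Hence $|\nu_t|,|\mu_t|\le8C\tau<M$. A player in the interior of her range has force in $[-1,1]$. ∎

We write $\pm r$ for a quantity of absolute value at most $r$.

**Lemma 3.3.** *Fix a solution and a gadget, and let $X$ be the sum of the gadget's inputs. The force on an input equals her partner's variable $\pm1$. Moreover, for every output $o$,*
$$F_s=a_s-2X\pm9,\qquad F_w=-s\pm1,\qquad F_o=a_o-2w\pm2.$$

*Proof.* Let $P$ be the sum of the short variables before the gadget, and let $Q$ be the sum of the long variables after $w$. In the first gadget, $P=0$. In any other, Lemma 3.2 applied to the preceding $\mu^\circ$ gives $|P|\le2$. The same lemma shows that
$$F_\nu=s+\mu+Q\qquad\text{and}\qquad F_\mu=w-P-X-\nu$$
lie in $[-1,1]$. The force on an input is her partner's variable plus $s+\mu+Q=F_\nu$. The remaining forces are
$$
\begin{aligned}
F_s&=a_s+\nu-P-X=a_s-2X+w-2P-F_\mu,\\
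F_w&=\mu+Q=-s+F_\nu,\\
F_o&=a_o+x_{o'}-(P+X+\nu+w)=a_o-2w+x_{o'}+F_\mu.
\end{aligned}
$$
The bounds follow from $|w|\le4$ and $|x_{o'}|\le1$. ∎

*Proof of Theorem 3.1.* Assign to node $u$ the value $1$ if $w_u=4$, the value $0$ if $w_u=-4$, and $\bot$ otherwise. Lemma 3.3 gives two rules.

1. Consider an arc out of $u$ with offset $a$. If $a-2w_u\ge4$, its six outputs equal $3$, and so its six inputs equal $1$. If $a-2w_u\le-4$, its six inputs equal $-1$.
2. If $a_s-2X\le-12$ in a gadget, then $s=-3$ and $w=4$. If $a_s-2X\ge12$, then $s=3$ and $w=-4$.

For a NOR gate, two inputs of value $0$ give $2X=24$, and so the output is $1$. An input of value $1$ gives $2X\le0$, and so the output is $0$.

A node of in-degree one negates a Boolean predecessor, whatever the offset. Thus both outputs of a PURIFY gate copy a Boolean input $u$. For an arbitrary input, $w_u\ge0$ forces $\bar v_1=0$ and $v_1=1$, while $w_u\le0$ forces $\bar v_2=1$ and $v_2=0$. All gates are therefore satisfied. ∎

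## 4 First-Price Auctions

We now embed ladder games in auctions.

**Theorem 4.1.** *For every constant $\gamma>0$, computing an $N^{-\gamma}$-equilibrium of a first-price auction with $N$ bidders, independent values and uniform tie-breaking is PPAD-complete, in both the discrete and the continuous model. In the discrete model, this holds even if every bidder has at most one nonzero value.*

**Notation.** Fix a ladder game, and let $\rho=\max_i\rho_i$. The construction has a small parameter $\delta$, the reciprocal of an integer. We use $O^*(\cdot)$ to hide factors that are polynomial in the size of the ladder game and independent of $\delta$. We write $y\approx y'$ if $|y-y'|=O^*(\delta)$. Taking $1/\delta$ to be a sufficiently large fixed polynomial makes all such errors smaller than the constants with which we compare them. We use values and bids in $[0,3]$, and rescale at the end.

Positive bids are indexed by *levels* $k$. For a vector $y$ indexed by levels, let $y(I)=\sum_{k\in I}y(k)$ and
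$$Ty(k)=\sum_{l<k}y(l)+\tfrac12y(k).$$
We will repeatedly use the identities
$$Ty(k+1)-Ty(k)=\tfrac12\big(y(k)+y(k+1)\big),\qquad\langle y,Ty\rangle=\tfrac12\Big(\sum_ky(k)\Big)^2. \tag{2}$$

### 4.1 The Construction

**Levels.** Let $h=2n+1$. Levels $1,\dots,h$ are *common*. Number the matched pairs $z=0,\dots,n/2-1$. Pair $z$ owns a *cell* consisting of the levels $k_z=h+1+2z$ and $k_z+1$. For a player $i$ in pair $z$, we also write $k_i=k_z$.

Each player $i$ has an interval of common levels,
$$I_i=\{2i-1,\dots,h-1\}\ \text{ if $i$ is short},\qquad I_i=\{2i,\dots,h\}\ \text{ if $i$ is long}.$$
Both kinds have even length. Let $e_i$ be the vector that alternates $+1,-1,\dots,+1,-1$ on $I_i$ and vanishes elsewhere. Two of these intervals overlap in an odd number of levels exactly when a short player precedes a long one. The overlap then starts and ends at even levels, where the long player's vector is $+1$ and the short player's is $-1$. Together with (2), this gives
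$$e_j(I_i)=K_{ij}\qquad\text{and}\qquad\langle e_i,Ty\rangle=-\tfrac12y(I_i). \tag{3}$$

**Bidders.** Bidders come in groups. Group $p$ has $N_p$ identical members and an intended support $S_p$.

| Group $p$ | $N_p$ | $S_p$ |
|---|---|---|
| *carrier* $i$, for each player $i$ | $1$ | $I_i\cup\{k_i,k_i+1\}$ |
| the *crowd* $c$ | $\delta^{-2}$ | all common levels |
| *ballast* $\hat z$, for each pair $z$ | $\delta^{-2}$ | $\{k_z+1\}$ |

The ballast makes ties matter in the cells. Each member of group $p$ has value $v_p$ with probability $\delta^3m_p/N_p$, and value $0$ otherwise. We call $m_p$ the *mass* of the group.

A *profile* $g$ lists, for each group $p$ and level $k$, the expected number of members who bid at level $k$, divided by $\delta^3$. We denote this entry by $g_p(k)$, and put $G=\sum_pg_p$ and $G_{-p}=G-g_p/N_p$.

**The nominal profile.** Let $\kappa=6$, $R=10\rho$, $W=16Rn^2$ and $A=8nW$. Define
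$$\alpha_h=0,\qquad\alpha_{h-1}=-\tfrac34W,\qquad\alpha_k=\alpha_{k+1}-W\ \ (k\le h-2),$$
and $\alpha_{h+1+y}=R(1-y^2)$ for $0\le y<n$. For a player $i$ in pair $z$, put
$$\omega_i=R(4z+1)+\rho_{i'},\qquad\omega_{\hat z}=R(4z+1)+1,\qquad q_i=2(\alpha_{k_z}+2z\omega_i)-\rho_{i'}.$$
The nominal profile $\bar g$ vanishes outside the supports $S_p$, and is defined on them as follows.

- Carrier $i$ has mass $\rho_{i'}$ at each of $k_i$ and $k_i+1$. At the top level of $I_i$, she has mass $q_i$ if she is long and $\frac32W+q_i$ if she is short. Her other masses are determined by $\bar g_i(k)+\bar g_i(k+1)=2(\alpha_{k+1}-\alpha_k)$ for $k,k+1\in I_i$.
- The crowd fills the common levels up to the totals $\bar G(k)=A$ for $k<h$ and $\bar G(h)=A/2$.
- Ballast $\hat z$ has mass $\kappa/\delta$ at level $k_z+1$.

**Bids and values.** Let $\beta_k=T\bar G(k)-\alpha_k$. Put $\theta_c=8n/(8n-1)$, and $\theta_p=1-2\delta\omega_p/\kappa$ for every other group. The bids are $0$ and
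$$b_k=1+\delta^3\beta_k,\qquad\text{and the values are}\qquad v_p=1+1/\theta_p.$$
We approximate scaled logarithmic utilities at two precisions:
$$
\begin{aligned}
u_p(g,k)&=-\theta_p\beta_k+TG(k)-\mathbf 1\{p\text{ is a carrier}\}\cdot Tg_p(k),\\
U_p(g,k)&=\delta^{-3}\ln(1-\delta^3\theta_p\beta_k)+TG_{-p}(k)+\tfrac{\delta^3}{24}G_{-p}(k)^2.
\end{aligned}
$$
In all profiles that we consider, ballast groups have mass $O^*(1/\delta)$ and the other groups have mass $O^*(1)$. Since also $\beta_k=O^*(1/\delta)$, we have $U_p\approx u_p$.

The next lemma says that $\bar g$ is an equilibrium to first order. Its proof is a direct calculation, given in Appendix A.

**Lemma 4.2.** *The bids $b_k$ are positive and increasing. On the common levels of their supports, carriers have nominal mass at least $R$ and the crowd has nominal mass at least $A/4$. For every group $p$, the function $u_p(\bar g,\cdot)$ is constant on $S_p$ up to $O^*(\delta)$. Every level outside $S_p$ is worse by at least $R/2$, with one exception: for ballast $\hat z$, level $k_z$ is worse by $1+O^*(\delta)$.*

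**Masses.** It remains to insert the biases. Define
$$\Psi_i(g)=\langle e_i,U_i(g,\cdot)\rangle-\langle e_i,U_c(g,\cdot)\rangle+U_{i'}(g,k_i+1)-U_{i'}(g,k_i).$$
Compute a rational number $t_i$ within $\delta^3$ of $\delta^2a_i-2\Psi_i(\bar g)$. Lemma 4.2 implies $t_i\approx0$.

Let $g^*$ be obtained from $\bar g$ by adding $t_i$ to the mass of each carrier $i$ at the lowest level of $I_i$. We set $m_p=\sum_kg_p^*(k)$ for every group. This completes the construction, which takes polynomial time.

### 4.2 Equilibria to First Order

We begin by translating the equilibrium conditions into the language of profiles.

**Lemma 4.3.** *Given a $\delta^{12}$-equilibrium, one can compute in polynomial time a profile $g$ with group masses $m_p$ and the following properties.*

*(a) If $g_p(k)>0$, then $k$ maximizes $u_p(g,\cdot)$ up to $O^*(\delta)$.*

*(b) If $i$ is a carrier and $g_i(k)>0$, then $k$ maximizes $U_i(g,\cdot)$ up to $O^*(\delta^3)$.*

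*(c) Every $y\ge0$ of total mass $m_c$ satisfies $\langle y-g_c,U_c(g,\cdot)\rangle\le O^*(\delta^3)$.*

*Proof.* Bidders of value zero bid zero. A bidder of positive value puts probability at most $\delta^6$ on bids that are more than $\delta^6$ from optimal. Move this probability to an optimal bid. The probabilities of positive values sum to $O^*(\delta^2)$, so each utility changes by at most $3\delta^6$. Afterwards, every bid in use is within $7\delta^6$ of optimal.

With a positive value, bidding zero yields $O^*(\delta^2)$, while every positive bid yields at least $1/2$. Hence such bidders never bid zero. Let $g$ be the resulting profile.

Consider a member $j$ of group $p$, and let $g_j$ be her contribution to $g_p$. The error term in Lemma 2.1 is $O^*(\delta^6)$. So, up to a constant independent of $k$ and an error of $O^*(\delta^3)$, the logarithm of her utility at level $k$, divided by $\delta^3$, equals
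$$\delta^{-3}\ln(1-\delta^3\theta_p\beta_k)+T(G-g_j)(k)+\tfrac{\delta^3}{24}(G-g_j)(k)^2. \tag{4}$$
Each level she uses therefore maximizes (4) up to $O^*(\delta^3)$. This proves (b). It also proves (a), because members of the other groups have individual mass $O^*(\delta)$.

A crowd member has mass $\delta^2m_c$. For her, (4) equals $V(k)-Tg_j(k)+O^*(\delta^3)$, where $V=U_c(g,\cdot)+\delta^2Tg_c$. Compare $g_j$ with $\delta^2y$, and sum over the crowd:
$$\langle y-g_c,V\rangle-\delta^2\langle y,Tg_c\rangle+\sum_j\langle g_j,Tg_j\rangle\le O^*(\delta^3).$$
By (2), the last sum equals $\delta^2m_c^2/2=\delta^2\langle g_c,Tg_c\rangle$. This proves (c). ∎

From now on, $g$ denotes this profile. We read the variable of player $i$ from the way her *partner* splits their cell:
$$x_i=\rho_i\cdot\frac{g_{i'}(k_i+1)-g_{i'}(k_i)}{g_{i'}(k_i+1)+g_{i'}(k_i)}\in[-\rho_i,\rho_i].$$
The next lemma shows that the denominator is positive, and that $x$ essentially determines $g$. Put $D_p=g_p-g_p^*$ and $D=\sum_pD_p$.

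**Lemma 4.4.** *Every $g_p$ vanishes outside $S_p$. For every carrier $i$,*
$$D_i(k_i+1)\approx x_{i'},\qquad D_i(k_i)\approx-x_{i'},\qquad T(D-D_i)\approx-x_i/2\ \text{ on }S_i.$$
*On the common levels, $D\approx0$, $D_i\approx x_ie_i$ and $D_c\approx-\sum_jx_je_j$.*

*Proof.* We proceed in four steps.

*Step 1: approximate supports.* Let $s_p(k)=\max_lu_p(g,l)-u_p(g,k)$, and define $s_p^*(k)$ in the same way from $g^*$. Each $D_p$ sums to zero. By (2),
$$\sum_p\langle D_p,u_p(g,\cdot)-u_p(g^*,\cdot)\rangle=\langle D,TD\rangle-\sum_i\langle D_i,TD_i\rangle=0.$$
Consequently,
$$\sum_{p,k}D_p(k)\big(s_p^*(k)-s_p(k)\big)=0.$$
We bound each term from below using Lemmas 4.2 and 4.3(a).

- If $k\notin S_p$, the term is at least $g_p(k)/4$.
- If $k\in S_p$ and $g_p(k)>0$, it is at least $-O^*(\delta)|D_p(k)|$.
- If $k\in S_p$ and $g_p(k)=0$, it is at least $s_p(k)/2-O^*(\delta)|D_p(k)|$, because $g_p^*(k)\ge1/2$.

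Let $E$ be the total mass of $g$ outside the supports. Ballast groups have singleton supports, and all other groups have mass $O^*(1)$. Hence $\sum_p\|D_p\|_1\le2E+O^*(1)$, and we obtain
$$\frac E4+\frac12\sum_{p}\ \sum_{k\in S_p:\ g_p(k)=0}s_p(k)\le O^*(\delta)\,\big(2E+O^*(1)\big).$$
It follows that $E\approx0$, and that $s_p\approx0$ throughout $S_p$. In particular, $D_{\hat z}\approx0$ for all $z$.

Both $u_p(g,\cdot)$ and $u_p(g^*,\cdot)$ are now constant on $S_p$ up to $O^*(\delta)$. Therefore, to the same precision,
$$T(D-D_i)\text{ is constant on }S_i,\qquad TD\text{ is constant on the common levels.} \tag{5}$$

*Step 2: the cells.* Apply (5) to carrier $i'$ at the levels $k_i$ and $k_i+1$. By (2), we get $D_i(k_i)+D_i(k_i+1)\approx0$. So carrier $i$ has mass $2\rho_{i'}+O^*(\delta)$ in her cell. This gives the claims about $D_i(k_i)$ and $D_i(k_i+1)$.

It also shows that $D$ sums to $O^*(\delta)$ over each cell, and hence over the common levels. The same holds for each $D_i$. Thus
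$$T(D-D_i)(k_i)\approx\tfrac12D_{i'}(k_i)\approx-x_i/2,$$
and (5) extends this to all of $S_i$.

*Step 3: the common levels.* By (5) and (2), we have $D(k)\approx(-1)^{k-1}D(1)$ for $k\le h$. These entries sum to $O^*(\delta)$, and $h$ is odd. Hence $D\approx0$ on the common levels.

Step 2 now gives $TD_i\approx x_i/2$ on $I_i$. Since $D_i\approx0$ below $I_i$, solving from the bottom up yields $D_i\approx x_ie_i$. The formula for $D_c$ follows from $D\approx0$.

*Step 4: exact supports.* These estimates show that each entry of $u_p(g,\cdot)$ differs from that of $u_p(\bar g,\cdot)$ by at most $2\rho$. Levels that were worse by $R/2=5\rho$ remain worse by at least $\rho$.

For ballast $\hat z$, the gap between levels $k_z$ and $k_z+1$ changes by $\frac12(D(k_z)+D(k_z+1))+O^*(\delta)\approx0$. So level $k_z$ remains worse by at least $1/2$. By Lemma 4.3(a), no level outside $S_p$ is used. ∎

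### 4.3 Equilibria to Second Order

The first-order analysis places no condition on $x$ beyond its range. The forces of the ladder game appear at scale $\delta^2$.

**Lemma 4.5.** *For every player $i$,*
$$U_{i'}(g,k_i+1)-U_{i'}(g,k_i)=\tfrac{\delta^2}{2}F_i(x)+O^*(\delta^3).$$

*Proof.* By Lemmas 4.2 and 4.4, carrier $i$ uses every level of $I_i$. Lemma 4.3(b) thus gives $\langle e_i,U_i(g,\cdot)\rangle=O^*(\delta^3)$. The crowd has mass at least $A/4-2n\rho\ge1$ at each common level. Applying Lemma 4.3(c) to $y=g_c+e_i$ and $y=g_c-e_i$ gives $\langle e_i,U_c(g,\cdot)\rangle=O^*(\delta^3)$. So the left-hand side of the lemma is $\Psi_i(g)+O^*(\delta^3)$.

We compute $\Psi_i(g)-\Psi_i(\bar g)$. Put $\Delta_p=g_p-\bar g_p$ and $\Delta=\sum_p\Delta_p$. Then $\Delta_p\approx D_p$, and $\Delta_{\hat z}=0$ for all $z$. The vector $\Delta_i$ is supported on $S_i$ and sums to $t_i$. The logarithmic terms do not depend on the profile, which leaves three contributions.

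First, the linear terms of carrier $i$ and of the crowd contribute, by (3),
$$\langle e_i,T(\Delta-\Delta_i)\rangle-\langle e_i,T(\Delta-\delta^2\Delta_c)\rangle=\tfrac12\Delta_i(I_i)-\tfrac{\delta^2}2\Delta_c(I_i).$$
Here the aggregate $\Delta$ cancels exactly, and only the two leave-one-out corrections remain. Lemma 4.4 and (3) give $-\Delta_c(I_i)\approx\sum_jK_{ij}x_j$.

Second, by (2), the linear terms of carrier $i'$ contribute $\frac12(\Delta_i(k_i)+\Delta_i(k_i+1))$. Together with $\frac12\Delta_i(I_i)$, this makes $t_i/2$.

Third, the quadratic terms are $O^*(\delta^3)$ at every level without ballast. At level $k_i+1$, we have $G_{-i'}(k_i+1)=\kappa/\delta+g_i(k_i+1)$. So this term changes by
$$\tfrac{\kappa\delta^2}{12}\Delta_i(k_i+1)+O^*(\delta^3)=\tfrac{\kappa\delta^2}{12}x_{i'}+O^*(\delta^3).$$

Adding up, and using the definition of $t_i$, we obtain
$$\Psi_i(g)=\frac{\delta^2}2\Big(a_i+\frac\kappa6x_{i'}+\sum_jK_{ij}x_j\Big)+O^*(\delta^3). \tag{6}$$
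Since $\kappa=6$, the expression in parentheses is $F_i(x)$. ∎

### 4.4 Proof of Theorem 4.1

Membership in PPAD was recalled in Section 2.1. For hardness, take a $\delta^{12}$-equilibrium of the auction above, and compute $g$ and $x$.

Suppose that $F_i(x)>1$. By Lemmas 4.5 and 4.3(b), carrier $i'$ does not use level $k_i$, and so $x_i=\rho_i$. Symmetrically, $F_i(x)<-1$ implies $x_i=-\rho_i$. Thus $x$ solves the ladder game. After dividing values and bids by $3$, Theorem 3.1 gives hardness in the discrete model at the inverse-polynomial error $\varepsilon=\delta^{12}/3$.

For the continuous model, replace each atom $v$ by the uniform distribution on $[v,v+\varepsilon/3]$. Take an $(\varepsilon/3)$-equilibrium, and let each atom play the bid distribution induced by its interval. Values in $[0,\varepsilon/3]$ bid zero, all winning probabilities are preserved, and utilities are $1$-Lipschitz in the value. We therefore obtain an $\varepsilon$-equilibrium of the discrete auction.

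Finally, add bidders whose value is always zero, or uniform on $[0,\varepsilon/3]$ in the continuous model, until $N^{-\gamma}\le\varepsilon/3$. Polynomially many suffice. They bid zero, which leaves the utility of positive bids unchanged and only makes bidding zero less attractive. ∎

## 5 All-Pay Auctions

In this section, we adapt the reduction to auctions in which every bidder pays her bid.

**Theorem 5.1.** *For every constant $\gamma>0$, computing an $N^{-\gamma}$-equilibrium of an all-pay auction with independent values and uniform tie-breaking is PPAD-hard, in both the discrete and the continuous model.*

A *negative* ladder game is defined as before, with $-x_{i'}$ in place of $x_{i'}$ in (1).

**Lemma 5.2.** *Finding a solution of a negative ladder game is PPAD-hard.*

*Proof.* Take an instance from Theorem 3.1. Negate the variable, the bias and the force of every long player. Each matched pair contains exactly one long player, so this negates both the matching term and $K$. Now reverse the order of the players and exchange the two labels. The matrix of the new ladder is $-K$, as required. ∎

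*Proof of Theorem 5.1.* Apply the construction of Section 4.1 to a negative ladder game, with $\kappa=3$, bids $b_k=\frac14+\delta^3\beta_k$ and values $v_p=1/\theta_p$. Put $Y_p(g,k)=TG_{-p}(k)-\sum_lG_{-p}(l)$, and redefine
$$U_p(g,k)=-\theta_p\beta_k+TG_{-p}(k)+\tfrac{\delta^3}{24}G_{-p}(k)^2+\tfrac{\delta^3}{2}Y_p(g,k)^2.$$
The numbers $t_i$ are computed from this $U_p$.

Exponentiate the expansion in Lemma 2.1. It shows that a bidder's utility, divided by $\delta^3v_p$, is given by this formula with $G-g_j$ in place of $G_{-p}$, up to a constant and an error of $O^*(\delta^3)$. The new square is $O^*(\delta)$, so $U_p\approx u_p$ still holds. Across crowd members, the square varies by only $O^*(\delta^4)$. Hence Lemmas 4.2–4.4 hold with the same proofs.

In the proof of Lemma 4.5, the new square changes between $\bar g$ and $g$ by
$$\delta^2\cdot\delta Y_p(\bar g,k)\cdot T(D-D_p/N_p)(k)+O^*(\delta^3).$$
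For carrier $i$ and for the crowd, both $\delta Y_p(\bar g,\cdot)$ and $T(D-D_p/N_p)$ are constant on $I_i$ up to $O^*(\delta)$. Their contributions to $\Psi_i$ are therefore $O^*(\delta^3)$.

For carrier $i'$, the factor $\delta Y_{i'}(\bar g,\cdot)$ rises by $\kappa/2+O^*(\delta)$ from level $k_i$ to level $k_i+1$. By Lemma 4.4, the last factor is $-x_{i'}/2+O^*(\delta)$ at both levels. Her contribution is thus $-\kappa\delta^2x_{i'}/4+O^*(\delta^3)$.

The coefficient of $x_{i'}$ in (6) becomes $\kappa/6-\kappa/2=-1$, so the forces are those of the negative ladder game. Lemma 5.2 and the argument of Section 4.4 complete the proof. ∎

## References

- [Ath01] S. Athey. Single crossing properties and the existence of pure strategy equilibria in games of incomplete information. *Econometrica*, 2001.
- [BDL+26] J. Brüstle, P. Dütting, S. Leonardi, T. Ponitka, M. Russo. Anonymous contracts. arXiv preprint, February 2026.
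- [BL06] J. Bulow, J. Levin. Matching and price competition. *American Economic Review*, 2006.
- [CCDP16] Y. Cai, O. Candogan, C. Daskalakis, C. Papadimitriou. Zero-sum polymatrix games: A generalization of minmax. *Mathematics of Operations Research*, 2016.
- [CDO15] X. Chen, D. Durfee, A. Orfanou. On the complexity of Nash equilibria in anonymous games. *STOC*, 2015.
- [CP23] X. Chen, B. Peng. Complexity of equilibria in first-price auctions under general tie-breaking rules. *STOC*, 2023.
- [DFHM24] A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Pure-Circuit: Tight inapproximability for PPAD. *Journal of the ACM*, 2024.
- [FGH+23] A. Filos-Ratsikas, Y. Giannakopoulos, A. Hollender, P. Lazos, D. Poças. On the complexity of equilibrium computation in first-price auctions. *SIAM Journal on Computing*, 2023.
- [FGHK24] A. Filos-Ratsikas, Y. Giannakopoulos, A. Hollender, C. Kokkalis. On the computation of equilibria in discrete first-price auctions. *EC*, 2024.
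- [FGHK25] A. Filos-Ratsikas, Y. Giannakopoulos, A. Hollender, C. Kokkalis. Equilibrium computation in first-price auctions with correlated priors. *EC*, 2025.
- [Liu26] Z. Liu. On the limits of anonymity in equilibrium computation. arXiv:2610.16848, 2026.
- [Tel48] B. D. H. Tellegen. The gyrator, a new electric network element. *Philips Research Reports*, 1948.

## Appendix

### A Omitted Content From Section 4: The Nominal Profile

*Proof of Lemma 4.2.* Put $y(k)=0$ on the common levels and $y(k)=k-h-1$ on the cell levels. Only the ballast has mass beyond $O^*(1)$, so $\beta_k=\kappa y(k)/(2\delta)+O^*(1)$. For every group $p$ other than the crowd, this gives
$$T\bar G(k)-\theta_p\beta_k\approx f_p(k):=\alpha_k+\omega_py(k).$$
Suppose that $p$ belongs to pair $z$, and let $\sigma=\omega_p-R(4z+1)\in[1,\rho]$. For a cell level $k_z+d$,
$$f_p(k_z+d)-f_p(k_z)=-Rd(d-1)+\sigma d. \tag{7}$$
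This equals $\sigma$ for $d=1$, and is at most $-2(R-\rho)$ for $d\notin\{0,1\}$. Moreover,
$$f_p(k_z)=R+4Rz^2+2z(R+\sigma)\in[R,Rn^2]. \tag{8}$$

*Masses.* Since $q_i=2f_i(k_i)-\rho_{i'}$, equation (8) gives $q_i\in[2R-\rho,W/8]$. From the top of $I_i$ down, the masses of a long carrier are
$$q_i,\quad\tfrac32W-q_i,\quad\tfrac12W+q_i,\quad\tfrac32W-q_i,\quad\dots$$
Those of a short carrier alternate between $\frac32W+q_i$ and $\frac12W-q_i$. All lie in $[R,\frac{13}8W]$. The carriers together have mass at most $2nW=A/4$ at each common level, which leaves at least $A/4$ for the crowd.

*Bids.* Between consecutive common levels, the increment of $\alpha$ is $1/(8n)$ times the increment of $T\bar G$. So $\beta$ increases there. Next, $\beta_{h+1}-\beta_h\ge A/4-R>0$. Beyond level $h+1$, the sequence $\alpha$ decreases, and so $\beta$ increases. Also $\beta_1>0$.

*The crowd.* We have $u_c(\bar g,k)=\alpha_k-\beta_k/(8n-1)$. By the preceding paragraph, this is constant on the common levels. For $k>h$,
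$$u_c(\bar g,k)-u_c(\bar g,h)\le R-\frac{A/4-R}{8n}\le2R-\frac W4\le-R.$$

*The ballast.* Here $u_p(\bar g,\cdot)\approx f_p$ and $\sigma=1$. The claims about cell levels follow from (7). On the common levels $f_p=\alpha\le0$, so the claim there follows from (8).

*The carriers.* Here $u_i(\bar g,\cdot)\approx\phi:=f_i-T\bar g_i$ and $\sigma=\rho_{i'}$. Between consecutive elements of $S_i$, the function $T\bar g_i$ rises by the average of the two masses. Hence $\phi$ is constant on $I_i$ by the recursion defining $\bar g_i$, and constant on her cell by (7).

The two constants agree. For a long carrier,
$$\phi(k_i)-\phi(h)=f_i(k_i)-\tfrac12(q_i+\rho_{i'})=0.$$
For a short carrier,
$$\phi(k_i)-\phi(h-1)=f_i(k_i)+\tfrac34W-\tfrac12\big(\tfrac32W+q_i+\rho_{i'}\big)=0.$$

It remains to check the levels outside $S_i$.

- A level below $I_i$ is worse by at least $W-\frac{13}{16}W$.
- For a short carrier, level $h$ is worse by $q_i/2\ge R-\rho/2$.
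- At every cell level $k$, we have $T\bar g_i(k)\ge T\bar g_i(k_i)-\rho/2$. By (7), each level of another cell is worse by at least $2(R-\rho)-\rho/2$.

All three margins exceed $R/2$ by more than the $O^*(\delta)$ error. ∎
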